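\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Rm}{\operatorname{Rm}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Div}{\operatorname{div}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\bT}{\mathbb{T}}

\title[Three-dimensional Ricci expanders with prescribed cone]{Relative expander entropy and three-dimensional Ricci expanders with prescribed asymptotic cone}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that every cone over a closed orientable Riemannian surface is the asymptotic cone of a complete gradient expanding Ricci soliton. No curvature or symmetry condition is imposed, and the topology may be prescribed. Namely, a compact orientable three-manifold with boundary carries such a soliton for every boundary metric if and only if it is irreducible and its fundamental group contains no $\mathbb{Z}^2$. The solitons are found as minimizers of a relative entropy.
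\end{abstract}

\maketitle

\section{Introduction}

By a \emph{pair} on a three-manifold we mean a Riemannian metric $g$ together with a smooth function $f$. We call a pair an \emph{expander} when it solves the gradient expanding Ricci soliton equations
\begin{equation}\label{ExpanderEqn}
\nabla^2 f=\Ric+\tfrac12 g, \qquad |\nabla f|^2+R=f.
\end{equation}
Here $R$ is the scalar curvature, and the second equation only fixes the additive constant in $f$. Let $X$ be a compact, connected, orientable three-manifold with non-empty boundary $\Sigma$, and let
$$
M=X\cup\left([1,\infty)\times\Sigma\right).
$$
A smooth metric $g_\Sigma$ on $\Sigma$ determines the cone $\gamma=dr^2+r^2g_\Sigma$. A pair is \emph{conical}, with asymptotic cone $\gamma$, if for large $r$ and every $j\geq 0$
\begin{equation}\label{ConicalEqn}
|\nabla_\gamma^j(g-\gamma)|+|\nabla_\gamma^j(f-r^2/4)|\leq C_jr^{-2-j}.
\end{equation}
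A conical expander generates a self-similar Ricci flow whose initial condition is the cone. Such flows are the basic models for the smoothing of conical singularities.

Lott--Wilson \cite{LW} asked whether there is an expander coming out of an arbitrary cone, and they constructed one as a formal power series. In dimension three, actual solutions have been obtained under a curvature or symmetry assumption, or by perturbation. Bryant \cite{Bryant} treated round links. Work of Schulze--Simon \cite{SS} and Deruelle \cite{Deruelle} covers two-spheres of Gauss curvature at least one; see \cite{CLL} for a recent second proof and \cite{DL} for perturbations. Further examples come from ODE methods; see \cite{NW} and its references. In dimension four, Bamler--Chen \cite{BC} used degree theory to treat cones of non-negative scalar curvature over spherical space forms. They asked whether the sign condition is needed. They also pointed out that minimization, which solves the corresponding problem for mean curvature flow, has no evident counterpart for Ricci flow.

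In this paper we settle the existence problem for orientable three-dimensional cones and determine which topologies occur. Recall that $X$ is \emph{irreducible} if every embedded two-sphere in its interior bounds a ball.

\begin{thm}\label{MainThm}
The following are equivalent:
\begin{enumerate}
\item $X$ is irreducible and $\pi_1(X)$ has no subgroup isomorphic to $\mathbb{Z}^2$;
\item For every metric $g_\Sigma$, there is a conical expander on $M$ with asymptotic cone $dr^2+r^2g_\Sigma$;
\item There is such an expander for some metric $g_\Sigma$.
\end{enumerate}
\end{thm}

Taking $X$ to be a handlebody or a product gives the following.

\begin{cor}
The cone over any closed, connected, orientable Riemannian surface is the asymptotic cone of a complete expander on an open handlebody. If $\Sigma_0$ is such a surface of genus at least two, then for any two metrics on $\Sigma_0$ there is a complete expander on $\mathbb{R}\times\Sigma_0$ whose ends are asymptotic to the two corresponding cones.
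\end{cor}

\begin{rem}
By Thurston's hyperbolization theorem, (1) says that the interior of $X$ has a convex cocompact hyperbolic metric. Thus Theorem \ref{MainThm} parallels the existence half of Ahlfors--Bers theory, with a metric on $\Sigma$ in place of a conformal class. Neither result is used below. We do not consider uniqueness or non-orientable $X$.
\end{rem}

Our approach is adapted from the study of self-expanders of mean curvature flow by Bernstein--Wang \cite{BW}, which develops a suggestion of Ilmanen. Their key observation concerns competitors confined to a region that is ``thin at infinity''. For these, the divergence theorem makes a truncated difference of two infinite weighted areas almost monotone in the truncation radius. This gives a relative entropy that is well defined and lower semicontinuous, and so can be minimized. We transfer this idea to the weighted volume $\int e^f\,dv$. When both pairs are expanders, a relative weighted volume was defined earlier by Deruelle--Schulze \cite{DS}.

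We show that each cone admits an \emph{expanding end} $(g_*,f_*)$, which is a conical expander defined on a set $\{r\geq r_*\}$. Fix one. Let $\cH$ be the set of conical pairs on $M$ that are \emph{thin} relative to $(g_*,f_*)$, in the Gaussian sense of \eqref{ThinEqn}, and that satisfy
\begin{equation}\label{pEqn}
p=p(g,f):=2\Delta f+|\nabla f|^2-R-f-3\leq 0.
\end{equation}
This is a lower bound for Perelman's weighted scalar curvature, and expanders have $p=0$. With $\chi$ the cutoff function of Section \ref{EntropySec}, set
\begin{equation}\label{EntropyEqn}
E_{rel}[g,f;\lambda]=\int_M\chi(f_*/\lambda)\,e^f\,dv_g-\int_{\{r\geq r_*\}}\chi(f_*/\lambda)\,e^{f_*}\,dv_{g_*}.
\end{equation}

\begin{thm}\label{ExistThm}
For every $(g,f)\in\cH$, the limit $E_{rel}[g,f]=\lim_{\lambda\to\infty}E_{rel}[g,f;\lambda]$ exists in $(-\infty,\infty]$.
\end{thm}

The expanders of Theorem \ref{MainThm} are provided by the next result.

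\begin{thm}\label{MinThm}
Suppose $X$ is irreducible and $\pi_1(X)$ contains no $\mathbb{Z}^2$. Then the infimum of $E_{rel}$ over $\cH$ is finite and is attained by an expander.
\end{thm}

No compactness theorem is available in $\cH$. Instead, we run the Ricci flow through singularities and prove a forward monotonicity formula for $E_{rel}$. This may be viewed as a noncompact counterpart of the formulas of Feldman--Ilmanen--Ni \cite{FIN}. It lets us replace any competitor by a complete expander of no greater entropy. That expander may have cusps, as the example of Ramos \cite{Ramos} does. We rule out cusps on a minimizer by a Dehn filling that lowers the entropy. This last step follows the idea of Perelman's variational proof that cusp tori in closed manifolds are incompressible; see \cite[Section 8]{Perelman} and \cite[Section 93]{KLNotes}.

\section{Notation and preliminaries}

\subsection{Basic notions}
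We write $Z=O_\infty(w)$ if $r^j|\nabla^j_\gamma Z|\leq C_jw$ for all $j\geq0$. The weighted measure of a pair is $d\mu=e^fdv_g$. Let $\Box=\partial_t-\Delta$. A \emph{flow} is a solution $(g(t),\varphi(t))$ of
$$
\partial_tg=-2\Ric,\qquad \Box\varphi=-\tfrac32 .
$$
Its \emph{rescaling} by $t_0>0$ is the flow $t_0^{-1}(g(t_0t),\varphi(t_0t))$. On subsets of the cone we also pull back by $r\mapsto\sqrt{t_0}\,r$. The \emph{slice} at time $t_0$ is the value of this rescaling at $t=1$. Set
$$
S=\nabla^2\varphi-t\Ric-\tfrac12g,\qquad P=2t\Delta\varphi+|\nabla\varphi|^2-t^2R-\varphi-3t .
$$
The slice at time $t$ has $p=P/t$ and $d\mu=u\,dv_{g(t)}$, where $u=t^{-3/2}e^{\varphi/t}$. One has
\begin{equation}\label{EvolEqn}
(\partial_t-\Delta_L)S=0,\qquad \Box P=-2|S|^2,\qquad (\partial_t+\Delta-R)u=t^{-2}Pu .
\end{equation}
The first identity holds because $\nabla^2\varphi$ and $\Ric$ solve the Lichnerowicz heat equation. The second follows from $\Box\Delta\varphi=2\langle\Ric,\nabla^2\varphi\rangle$, $\Box|\nabla\varphi|^2=-2|\nabla^2\varphi|^2$ and $\Box R=2|\Ric|^2$. The third is a direct computation. The tensor $S$ has been used to detect expanders in \cite{CLP,DSS}. The second identity is the expanding form of a known formula for the weighted scalar curvature; see \cite{Streets}.

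Note that $P-2t\tr S=|\nabla\varphi|^2+t^2R-\varphi$. Hence the slices of a flow with $P\equiv0$ are expanders.

\subsection{Singular Ricci flows}\label{SingularSec}
By Kleiner--Lott \cite[Theorem 1.3]{KL}, Perelman's flows with surgery from a closed orientable Riemannian three-manifold subconverge to a Ricci flow spacetime $\cM$ as the surgery parameter tends to zero. The convergence is smooth on compact subsets. Our singular flows are always such limits, and they start at time $t=1$. We use the following facts.

\smallskip
\noindent(F1) \cite[Theorem 1.3]{KL}. On $\cM_{\leq T}$ the function $R$ is proper and bounded below. Hamilton--Ivey pinching holds, so $|\Rm|\leq C(R_++(t-1)^{-1})$. Wherever $R$ exceeds a constant depending on $\cM$ and $T$,
\begin{equation}\label{GradEqn}
|\nabla R|\leq CR^{3/2},\qquad|\partial_tR|\leq CR^2 .
\end{equation}
Here $C$ is universal.

\smallskip
\noindent(F2) \cite[Theorem 1.13]{KL}. In each component of $\cM_t$, the worldlines of all but finitely many points extend back to the initial time.

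\smallskip
\noindent(F3) Pseudolocality \cite[Theorem 6.1]{Lai}, \cite[Theorem 2.4]{CM}. There is an $\epsilon_0>0$ with the following property. Suppose a ball $B_1(x,\rho)\subset\cM_1$, scaled to unit size, is $\epsilon_0$-close in $C^{[1/\epsilon_0]}$ to a Euclidean ball. Then the worldlines through $B_1(x,\epsilon_0\rho)$ exist for a time $(\epsilon_0\rho)^2$, and $|\Rm|\leq(\epsilon_0\rho)^{-2}$ along them during this time.

\smallskip
\noindent(F4) For each $A$ there is a $Q(A)$ with the following property. Suppose that $4\rho^2<t-1$ and that $B_t(x,\rho)$ has volume at least $\rho^3$. Suppose also that $B_t(x,2\rho)$ is relatively compact and survives back to time $t-2\rho^2$ with $|\Rm|\leq\rho^{-2}/10$. Then \eqref{GradEqn} holds at all points of $B_t(x,A\rho)$ where $R\geq Q(A)\rho^{-2}$.

For flows with small surgery parameter, (F4) is \cite[Proposition 6.3(b)]{Perelman}; see also \cite[Sections 84--85]{KLNotes}. It passes to $\cM$ by smooth convergence.

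\smallskip
These facts give a maximum principle. If $\Box w\leq0$ and $w\leq C(1+R_+)^{1/2}$ on $\cM_{\leq T}$, then $w\leq\max_{\cM_1}w$. Indeed, $w-\epsilon(R+t)$ is a strict subsolution, and it attains its maximum by (F1).

\subsection{Expanding ends and decay estimates}
An \emph{exterior flow} is a flow on $\{r>\Lambda\sqrt t,\ 0<t\leq T\}$ that satisfies
\begin{equation}\label{ExteriorEqn}
\tfrac12\gamma\leq g\leq2\gamma,\qquad g-\gamma=O_\infty(tr^{-2}),\qquad\varphi-r^2/4=O_\infty(t^2r^{-2}).
\end{equation}
Unless stated otherwise, $T=1$. Integrating in time gives $g=\gamma-2t\Ric_\gamma+O_\infty(t^2r^{-4})$. As $\Ric_\gamma(\partial_r,\cdot)=0$, it follows that
\begin{equation}\label{RadialEqn}
|\nabla r|^2=1+O_\infty(t^2r^{-4}),\qquad S=O_\infty(tr^{-2}),\qquad P=O_\infty(t^2r^{-2}).
\end{equation}

\begin{lem}\label{EndLem}
Suppose an exterior flow has $P\leq0$, and $P(\cdot,1)$ has a zero in each component of $\{r>\Lambda\}$. Then $P\equiv0$ and the flow is invariant under rescaling.
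\end{lem}

\begin{proof}
By \eqref{EvolEqn} and the strong maximum principle, $P\equiv0$ and $S\equiv0$. Thus $\partial_t\varphi=tR$ and $|\nabla\varphi|^2+t^2R=\varphi$. Taking the gradient of the last equation gives $2\Ric(\nabla\varphi)+t\nabla R=0$. This says that the vector field $\nabla\varphi$ is independent of time. Letting $t\to0$ shows $\nabla\varphi=\frac r2\partial_r$. Hence
$$
t\partial_tg+\cL_{\frac r2\partial_r}g=g,\qquad t\partial_t\varphi+\tfrac r2\partial_r\varphi=\varphi,
$$
which is the claimed invariance.
\end{proof}

Such a flow extends by scaling to all $t>0$. We call it, and also its slice, an \emph{expanding end}. Let $(g_*,\varphi_*)$ be an expanding end with slice $(g_*,f_*)$. For a conical pair $(g,f)$ put
$$
h=g-g_*,\qquad y=f-f_*,\qquad V^l=g^{ij}\left(\Gamma(g)^l_{ij}-\Gamma(g_*)^l_{ij}\right).
$$
The pair is \emph{thin} if, for some $\rho$,
\begin{equation}\label{ThinEqn}
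\int_{\{r>\rho\}}\left(|h|^2+r^2|V|^2+y^2\right)e^{r^2/2}\,dv_\gamma<\infty .
\end{equation}
A family of pairs is \emph{uniformly thin} if $\rho$, this integral and the constants in \eqref{ConicalEqn} on $\{r>\rho\}$ are all uniformly bounded.

\begin{prop}\label{DecayProp}
The following hold.
\begin{enumerate}
\item At $t=1$ an exterior flow satisfies $\int_{\{r>2\Lambda\}}(|S|^2+P^2)e^{r^2/2}\,dv\leq C$. Here $C$ depends only on $\gamma$, $\Lambda$ and the constants in \eqref{ExteriorEqn}.
\item The expanding ends with given $\Lambda$ and given constants in \eqref{ExteriorEqn} are uniformly thin.
\item Suppose a flow on $\{r>\Lambda'\sqrt t,\ t\geq1\}$ satisfies \eqref{ExteriorEqn} and its slice at $t=1$ is thin. Then its slices are uniformly thin.
\end{enumerate}
\end{prop}

\begin{proof}
We use the energies $I_L$ of Lemma \ref{EnergyLem}. For (1), apply that lemma with $(Z,V,z)=(S,0,P)$. Its hypotheses hold by \eqref{EvolEqn} and \eqref{RadialEqn}. For fixed $L$, the energy $I_L(t)$ stays bounded as $t\to0$. So \eqref{EnergyEqn} gives $I_L(1)\leq 2C$, and we let $L\to\infty$.

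For (2) and (3), use $g_*(t)$ as the background metric. Take $Z=g-g_*$, $z=\varphi-\varphi_*$ and $V$ as above. DeTurck's formula for the Ricci tensor gives
$$
\left|\partial_tZ-g^{ij}\nabla_i\nabla_jZ+\cL_Vg\right|\leq C\left(|\Rm_{g_*}||Z|+|\nabla Z|^2\right).
$$
By the contracted Bianchi identity, $g^{ij}\partial_t\Gamma(g)^l_{ij}=0$ along any Ricci flow. Therefore
$$
|\partial_tV|\leq Cr^{-2}|\nabla Z|+Cr^{-3}|Z| .
$$
Finally,
$$
\Box_{g_*}z=(g^{ij}-g_*^{ij})\nabla_i\nabla_j\varphi-V(\varphi).
$$
Together with \eqref{ExteriorEqn}, these three formulas give \eqref{SystemEqn}. Now (2) follows in the same way as (1). In case (3), \eqref{EnergyEqn} gives $I_L(t)\leq I_L(1)+2C$, and $I_L(1)$ is bounded independently of $L$.
\end{proof}

\section{Relative expander entropy}\label{EntropySec}
Fix an expanding end $(g_*,f_*)$ and a set $\{r\geq r_*\}$ in its domain. Its existence is shown in Lemma \ref{BlowdownLem}, whose proof does not use this section.

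Fix a smooth non-increasing function $\zeta$ with $\zeta=1$ on $(-\infty,1]$ and $\zeta=0$ on $[2,\infty)$. For a function $\xi$ of one variable write $\dot\xi(s)=s\xi'(s)$. Set
$$
\theta=-\dot\zeta\geq0,\qquad\chi=\zeta+2\theta,\qquad\text{so that}\quad-\dot\chi=\theta-2\dot\theta .
$$
Let $\xi_\lambda=\xi(f_*/\lambda)$, extended inward by the constant $\xi(0)$. We use \eqref{EntropyEqn} for pairs on any manifold that contains the conical end. The value $+\infty$ is allowed.

The next result contains Theorem \ref{ExistThm}. It is the analog of \cite[Theorem 3.1]{BW}.

\begin{thm}\label{AlmostMonoThm}
Let $(g,f)$ be a thin pair with $p\leq0$. There are $\lambda_0$ and $C$ so that, for $\lambda_2\geq\lambda_1\geq\lambda_0$,
$$
E_{rel}[g,f;\lambda_2]\geq E_{rel}[g,f;\lambda_1]-C\lambda_1^{-1/4}.
$$
The constants are uniform over uniformly thin families. Consequently, $E_{rel}[g,f]$ exists and is at least $E_{rel}[g,f;\lambda]-C\lambda^{-1/4}$ for all $\lambda\geq\lambda_0$.
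\end{thm}

The following identity takes the place of the calibration argument in \cite{BW}.

\begin{lem}\label{DivergenceLem}
For a thin pair and large $\lambda$,
$$
\int(\theta-2\dot\theta)_\lambda\,(d\mu-d\mu_*)=-\int\theta_\lambda\,p\,d\mu+O(\lambda^{-1/4}).
$$
The error is uniform over uniformly thin families.
\end{lem}

\begin{proof}
Derivatives are taken with respect to $g_*$. The annulus $A_\lambda=\{\lambda\leq f_*\leq2\lambda\}$ has volume $O(\lambda^{3/2})$. So the Cauchy--Schwarz inequality and \eqref{ThinEqn} give
\begin{equation}\label{AnnulusEqn}
\lambda^{-1}\int_{A_\lambda}\left(|h|+r|V|+|y|\right)d\mu_*\leq C\lambda^{-1/4}.
\end{equation}
Interpolating between \eqref{ConicalEqn} and \eqref{ThinEqn} on unit balls gives $|\nabla^jh|+|\nabla^jy|\leq Ce^{-r^2/6}$ for $j\leq2$. Hence terms that are quadratic in these quantities, with coefficients of polynomial growth, have exponentially small $\mu_*$-integral over $A_\lambda$. We write $\approx$ for equality up to such terms.

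Let $\Delta_*=\Delta+\nabla f_*\cdot\nabla$, let $\Div_*=e^{-f_*}\Div e^{f_*}$, and let $w=y+\frac12\tr h$. The first variation of $R-2\Delta f-|\nabla f|^2$ at $(g_*,f_*)$ is
$$
\Div_*\Div_*h-\langle h,\Ric-\nabla^2f_*\rangle-2\Delta_*w .
$$
Since $\Ric-\nabla^2f_*=-\frac12g_*$ and $p(g_*,f_*)=0$, we get
$$
p\approx2\Delta_*w-w-\Div_*\Div_*h,\qquad d\mu-d\mu_*\approx w\,d\mu_* .
$$
By the divergence theorem,
$$
\int\theta_\lambda\,p\,d\mu\approx\int\left((2\Delta_*\theta_\lambda-\theta_\lambda)w-\langle h,\nabla^2\theta_\lambda\rangle\right)d\mu_* .
$$
From \eqref{ExpanderEqn} we have $\Delta_*f_*=f_*+\frac32$. On $A_\lambda$ we also have $|\nabla f_*|^2\leq C\lambda$ and $|\nabla^2f_*|\leq C$. Thus $\Delta_*\theta_\lambda=\dot\theta_\lambda+O(\lambda^{-1})$ and $\nabla^2\theta_\lambda=O(\lambda^{-1})$. The claim now follows from \eqref{AnnulusEqn}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{AlmostMonoThm}]
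The truncated entropies are either all infinite, and there is nothing to prove, or all finite. In the second case, $\lambda\partial_\lambda\chi_\lambda=(\theta-2\dot\theta)_\lambda$ and Lemma \ref{DivergenceLem} give
$$
\lambda\frac{d}{d\lambda}E_{rel}[g,f;\lambda]=-\int\theta_\lambda\,p\,d\mu+O(\lambda^{-1/4})\geq-C\lambda^{-1/4}.
$$
Integrating proves the inequality. The inequality in turn shows that the lower and upper limits as $\lambda\to\infty$ agree.
\end{proof}

\section{Long-time limits}\label{LimitSec}
In this section we flow a conical pair $(g,f)$ on $M$ and extract a complete expander. By \eqref{ConicalEqn}, $p_0=\max\{0,\sup p\}$ is finite, and $p(g,f+p_0)\leq0$.

We first approximate by closed manifolds. Fix a smooth concave function $G$ with $G(s)=s$ for $s\leq1$ and $G$ constant for $s\geq2$. For large $k$ let $G_k(s)=k^2G(s/k^2)$. Then $G_k(f)=f$ on $X\cup\{r\leq k\}$, and $G_k(f)$ is constant on $\{r\geq3k\}$. Moreover,
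$$
p(g,G_k(f))-G_k'\,p=(2G_k''+G_k'^2-G_k')|\nabla f|^2-(1-G_k')(R+3)-(G_k-fG_k')\leq0 .
$$
On $\{3k\leq r\leq4k\}$ interpolate, at scale $k$, from $g$ to $dr^2+k^2g_\Sigma$. Here $p=-R-G_k-3$ remains negative. Doubling $X\cup\{r\leq5k\}$ gives a closed manifold $Y_k$. The function $G_k(f)+p_0$ defines a pair on $Y_k$ with $p\leq0$.

We smooth $r$ at scale $k$ near the doubling surface. Let $\cM^k$ be a singular flow starting from $Y_k$, and extend $r$ to be constant along worldlines.

The constants $\Lambda$ and $C_1$ below depend only on $\gamma$ and are fixed in the course of the proofs. Let $\cS$ be the set of complete, possibly disconnected, expanders $(N,g,f)$ with the following properties.
\begin{itemize}
\item[(S1)] $N$ contains $\{r>\Lambda\}$, and there $(g,f)$ is an expanding end with the constants of Lemma \ref{ExteriorLem}(3). Every component of the \emph{core} $N^c=N\setminus\{r>2\Lambda\}$ meets its boundary $\Sigma=\{r=2\Lambda\}$.
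\item[(S2)] $|f|+|\Rm|\leq C_1$ on $N^c$.
\item[(S3)] Let $K\subset N^c$ be a compact three-dimensional submanifold that contains a neighborhood of $\Sigma$ and whose components all meet $\Sigma$. Then $K$ embeds in $X$ by a map that is the identity on $\Sigma$.
\end{itemize}
The core may be noncompact. Convergence to $N$ means smooth pointed convergence with one base point in each conical end, by maps that are the identity on compact subsets of $\{r>\Lambda\}$. Base points whose distance diverges lie in different components of $N$.

\begin{thm}\label{LimitThm}
Suppose $X$ is irreducible. There are a subsequence of the $\cM^k$ and times $t_i\to\infty$ with the following property. If $k_i\to\infty$ fast enough, then the slices of $\cM^{k_i}$ at time $t_i$ subconverge to an element of $\cS$.
\end{thm}

These slices are defined using the potential of the next lemma.

\begin{lem}\label{PotentialLem}
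On $\cM^k$ there is a solution of $\Box\varphi=-\frac32$ with initial value $G_k(f)+p_0$ that is bounded on bounded time intervals. It satisfies $P\leq0$. If $\eta\geq0$ is smooth on $\cM^k_{\leq T}$ and locally constant outside a compact set, then
\begin{equation}\label{VolumeEqn}
\int_{\cM^k_T}\eta\,d\mu\leq\int_{\cM^k_1}\eta\,d\mu+\int_1^T\!\!\int_{\cM^k_t}\left(\eta\,p+t\,\Box\eta\right)d\mu\,\frac{dt}t .
\end{equation}
\end{lem}

\begin{proof}
Solve the heat equation for $\varphi+\frac32t$ on the approximating flows with surgery. At each surgery, extend over the caps by any smooth function with values in the initial range. Interior estimates give a limit on $\cM^k$.

By (F1), a point where $R$ is large has a backward parabolic neighborhood of size comparable to $R^{-1/2}$ on which $|\Rm|\leq CR$. Interior estimates there give $|\nabla\varphi|\leq C(1+R_+)^{1/2}$ on $\cM^k_{\leq T}$. The maximum principle now applies to the subsolution $(1+|\nabla\varphi|^2)^{1/2}$ and shows that $\nabla\varphi$ is bounded. Interior estimates for $\nabla\varphi$ then give $|\nabla^2\varphi|\leq C(1+R_+)^{1/2}$. So the maximum principle applies to $P$, and $P\leq0$.

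For $a>0$ let $\omega=(1-R/a)_+^3$. It has compact support in $\cM^k_{\leq T}$. As a convex non-increasing function of $R$, it satisfies $\Box\omega\leq0$. By \eqref{EvolEqn},
$$
\frac d{dt}\int\eta\omega\,d\mu\leq\int\left(t^{-1}\eta\omega p+\omega\,\Box\eta-2\langle\nabla\eta,\nabla\omega\rangle\right)d\mu .
$$
Integrate in $t$ and let $a\to\infty$. Then $\omega\to1$ smoothly on compact sets. Since $p\leq0$, Fatou's lemma gives \eqref{VolumeEqn}.
\end{proof}

\begin{lem}\label{ExteriorLem}
There are $\Lambda\geq1$ and $C_0$ depending only on $\gamma$, and $\rho$ and $C'$ depending also on the pair, so that the following hold.
\begin{enumerate}
\item For large $k$, the worldlines with $r>\max\{\rho,\Lambda\sqrt t\}$ exist up to time $t$. For $t\geq\rho^2$, one has $|\varphi|\leq C_0t+C'$ on $\cM_t^k\setminus\{r>2\Lambda\sqrt t\}$.
\item As $k\to\infty$, a subsequence converges on $\Omega=\{r>\max\{\rho,\Lambda\sqrt t\},\ t\geq1\}$ to a flow $(g,\varphi)$. It has $P\leq0$, and $(g,\varphi-p_0)$ satisfies \eqref{ExteriorEqn}.
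\item For any $t_i\to\infty$, the rescalings of this flow by $t_i$ subconverge to an exterior flow with $P\leq0$. Its constants depend only on $\gamma$.
\end{enumerate}
\end{lem}

\begin{proof}
For large $r$ and $k$, the initial data viewed at scale $r$ are smoothly close to a compact family of models determined by $\gamma$. Hence, for suitable $\rho$ and $\Lambda$, (F3) gives the existence of the worldlines and the bound $|\Rm|\leq Cr^{-2}$ on $\{4r>\max\{\rho,\Lambda\sqrt t\}\}$. Next apply Shi's local estimates in the form that uses bounds on the initial data \cite[Theorem 3.29]{MT}. They give $|\nabla^j\Rm|\leq C_jr^{-2-j}$ on $\{2r>\max\{\rho,\Lambda\sqrt t\}\}$. Thus $g(t)-g(1)=O_\infty(tr^{-2})$ there. Enlarging $\Lambda$ and $\rho$ gives the first condition in \eqref{ExteriorEqn} on $\{r\leq k\}$.

To bound $\varphi$, let $\tau=t+\rho^2$. Choose a smooth function $\beta(s)\geq s$ that is constant on $[0,2\Lambda^2]$ and equals $s$ for large $s$. Let $b=\tau\beta(r^2/\tau)$ on $\{r>\Lambda\sqrt\tau\}$, and let $b=\tau\beta(0)$ on the rest of $\cM^k$. Then $|\Box b|\leq C(\gamma)$, and the maximum principle gives
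$$
-\tfrac32t-C'\leq\varphi\leq b+C(\gamma)t+C'.
$$
This proves (1).

Local parabolic estimates now give $\varphi=O_\infty(r^2)$ on $\Omega\cap\{r\leq k\}$. Integrating $\partial_t\varphi=\Delta\varphi-\frac32$ gives $\varphi(t)-\varphi(1)=O_\infty(t)$. Hence $\Delta\varphi-\frac32=O_\infty(tr^{-2})$, and integrating again gives $\varphi(t)-\varphi(1)=O_\infty(t^2r^{-2})$. This proves (2).

For each $j$, the constants in these estimates for $j$ derivatives depend only on $\gamma$ and $j$ once $r$ and $t$ are large. The constant $p_0$ and the initial errors \eqref{ConicalEqn} scale away as $t_i\to\infty$. This proves (3).
\end{proof}

From now on $k$ runs through the subsequence in (2). For $t\leq(k/\Lambda)^2$ the worldlines of the doubling surface divide $\cM^k$ into two halves. Indeed, assign each point whose worldline reaches $t=1$ to the half of $Y_k$ in which it starts. By (F2), this extends to a locally constant assignment off the doubling surface.

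We regard $\Omega\cap\{r\leq k\}$ as a subset of the first half. Suppose $\eta$ is a function on $\Omega$ that equals $1$ near the inner boundary and vanishes for large $r$. We extend it by $1$ inward and by $0$ to the second half. For fixed $T$ and large $k$, \eqref{VolumeEqn} then applies to $\eta$.

\begin{lem}\label{BlowdownLem}
For some $t_i\to\infty$, the limit in Lemma \ref{ExteriorLem}(3) is an expanding end. In particular, $\gamma$ admits an expanding end.
\end{lem}

\begin{proof}
On $\Omega$ let $\ell=\varphi/t$, and let $\eta=\zeta(\ell/\lambda)$ with $\lambda$ large. For $t\geq\rho^2$ let $J(t)$ be the integral of $-p\,d\mu$ over $\{2\Lambda<r/\sqrt t<3\Lambda\}$. In \eqref{VolumeEqn}, discard the left side and the rest of the term $\eta p$. Letting $k\to\infty$ gives
\begin{equation}\label{AverageEqn}
\int_{\rho^2}^TJ\,\frac{dt}t\leq C_\lambda+\int_1^T\Phi_\lambda\,\frac{dt}t,\qquad\Phi_\lambda(t)=\int t\,\Box\eta\,d\mu .
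\end{equation}
Since $t\Box\ell=-\ell-\frac32$, an integration by parts gives
\begin{align*}
\Phi_\lambda&=\lambda^{-1}\int\zeta'(\ell/\lambda)\left(t\Delta\ell+t|\nabla\ell|^2-\ell-\tfrac32\right)d\mu\\
&=\lambda^{-1}\int\zeta'(\ell/\lambda)\,(p-\tr S)\,d\mu .
\end{align*}
This expression is scale invariant. On an exterior flow it is $O(\lambda^{-1/4})$, by Proposition \ref{DecayProp}(1) and the Cauchy--Schwarz inequality. So Lemma \ref{ExteriorLem}(3) gives $\limsup_{t\to\infty}|\Phi_\lambda(t)|\leq C\lambda^{-1/4}$.

Divide \eqref{AverageEqn} by $\log T$ and let $T\to\infty$. We obtain $\liminf_{t\to\infty}J\leq C\lambda^{-1/4}$ for every large $\lambda$. Choose $t_i\to\infty$ with $J(t_i)\to0$ and apply Lemma \ref{EndLem}. For the last claim, start from any pair that equals $(\gamma,r^2/4)$ outside a compact set.
\end{proof}

\begin{proof}[Proof of Theorem \ref{LimitThm}]
Take the $t_i$ of Lemma \ref{BlowdownLem} and rescale $\cM^{k_i}$ by $t_i$. If $k_i$ grows fast enough, these flows converge to an expanding end on $\{r>\Lambda\sqrt t,\ 0<t\leq1\}$. Let $x$ be a base point on $\{r=3\Lambda\}$, and fix $\bar d>0$.

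By (F4), there is a $Q$ such that \eqref{GradEqn} holds on $B_t(x,2\bar d+2)\cap\{R\geq Q\}$ for $t\in[\frac12,1]$ and large $i$. We take $Q$ larger than $C_0$ and larger than the bound for $R$ on $\{r\geq2\Lambda\}$. Let $d_i$ be the largest $d\leq\bar d$ for which $R\leq Q$ on $B_1(x,d)$.

Integrating \eqref{GradEqn} and using (F1), we find a $c\in(0,\frac12)$, independent of $i$, with the following property. The ball $B_1(x,d_i+c)$ is relatively compact, it survives back to time $1-c$, and $|\Rm|\leq CQ$ on this parabolic neighborhood. Here $c$ is so small that lengths at most double, which keeps the worldlines inside $B_t(x,2\bar d+2)$.

The flows are noncollapsed at $x$ and $\varphi$ is locally bounded. So a subsequence converges smoothly on $B_1(x,d_i+\frac c2)\times(1-\frac c2,1]$. The limit has $P\leq0$ and $P(x,1)=0$. By the strong maximum principle $P\equiv0$, so the limit is an expander. Off $\{r>2\Lambda\}$ it therefore satisfies
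$$
R=f-|\nabla f|^2\leq C_0<Q .
$$
Thus $R<Q$ on $B_1(x,d_i+\frac c4)$ for large $i$, which forces $d_i=\bar d$. A diagonal argument gives a complete expander satisfying (S1). The bounds $|f|\leq C_0$ and $R\leq C_0$ on the core, together with pinching, give (S2).

Let $K$ be as in (S3). For large $i$ it embeds in $\cM^{k_i}_{t_i}$, with $\Sigma$ mapped to $\{r=2\Lambda\sqrt{t_i}\}$. After enlarging $K$ slightly, the finitely many exceptional points of (F2) that lie in $K$ are interior points. Remove small open balls around them and follow the worldlines back to $t=1$. This embeds the punctured $K$ in $X\cup\{r\leq2\Lambda\sqrt{t_i}\}\cong X$ by a map that is the identity on $\Sigma$.

Each new boundary sphere bounds a ball in $X$. Every component of the image meets $\partial X$, so the interiors of these balls miss the image and each other. The embedding therefore extends to $K$.
\end{proof}

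\section{Forward monotonicity}
We keep the notation of Sections \ref{EntropySec} and \ref{LimitSec}. By Proposition \ref{DecayProp}(2), the family $\cS$ is uniformly thin. So Theorem \ref{AlmostMonoThm} defines $E_{rel}[N]$ for $N\in\cS$.

\begin{thm}\label{ReplaceThm}
Suppose $X$ is irreducible. For every $(g,f)\in\cH$ there is an $N\in\cS$ with $E_{rel}[N]\leq E_{rel}[g,f]$.
\end{thm}

Fix $(g,f)\in\cH$, so that $p_0=0$. By Proposition \ref{DecayProp}(3), the slices of the flow on $\Omega$ are uniformly thin. Let $E^k(t;\lambda)$ be the truncated entropy of the slice at time $t$ of the first half of $\cM^k$.

\begin{prop}\label{MonotoneProp}
There are $\lambda_0$ and $C$ so that, for $\lambda\geq\lambda_0$ and $T>1$,
$$
\limsup_{k\to\infty}\left(E^k(T;\lambda)+\int_1^T\!\!\int\zeta_\lambda|p|\,d\mu\,\frac{dt}t\right)\leq E_{rel}[g,f;\lambda]+C\lambda^{-1/4}\log T .
$$
\end{prop}

\begin{proof}
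We use \eqref{VolumeEqn} with $\eta=\chi(\varphi_*/(\lambda t))$, which equals $\chi_\lambda$ on each slice. We first compute $\int t\Box\eta\,d\mu$ for the flow on $\Omega$. By scaling, we may do so at $t=1$. There $\partial_t(\varphi_*/t)=R_{g_*}-f_*=-|\nabla f_*|^2$, and so
$$
\Box\eta=-\dot\chi_\lambda+e,\qquad e=\lambda^{-1}\chi'(f_*/\lambda)R_{g_*}-\Delta_g\chi_\lambda .
$$
Let $e_*$ be the value of $e$ when $g=g_*$. Then $-\dot\chi_\lambda+e_*=-\Delta_*\chi_\lambda$, which has $\mu_*$-integral zero. Both $e$ and $e_*$ are supported in $A_\lambda$, and
$$
|e_*|\leq C\lambda^{-1},\qquad|e-e_*|\leq C\lambda^{-1}(|h|+r|V|).
$$
By \eqref{AnnulusEqn} and Lemma \ref{DivergenceLem},
\begin{align*}
\int\Box\eta\,d\mu&=\int\left((\theta-2\dot\theta)_\lambda+e_*\right)(d\mu-d\mu_*)+\int(e-e_*)\,d\mu\\
&=-\int\theta_\lambda\,p\,d\mu+O(\lambda^{-1/4}).
\end{align*}
For $t\leq T$ both sides involve only a compact part of $\Omega$. So the same identity holds on $\cM^k$, with an additional error that tends to zero as $k\to\infty$. Insert it in \eqref{VolumeEqn}. The claim follows because $\chi-\theta\geq\zeta$ and $p\leq0$.
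\end{proof}

\begin{proof}[Proof of Theorem \ref{ReplaceThm}]
We may assume $E_{rel}[g,f]<\infty$. Take the $t_i$ of Theorem \ref{LimitThm}, and choose $\lambda_i\to\infty$ with $\lambda_i^{-1/4}\log t_i\to0$. If $k_i$ grows fast enough, Proposition \ref{MonotoneProp} gives
$$
\limsup_{i\to\infty}E^{k_i}(t_i;\lambda_i)\leq E_{rel}[g,f].
$$
For $\lambda_0\leq\lambda\leq\lambda_i$, the difference $E^k(t_i;\lambda)-E^k(t_i;\lambda_i)$ involves only a compact part of $\Omega$. By Theorem \ref{AlmostMonoThm}, its limit as $k\to\infty$ is at most $C\lambda^{-1/4}$. After increasing the $k_i$, we thus have
$$
\limsup_{i\to\infty}E^{k_i}(t_i;\lambda)\leq E_{rel}[g,f]+C\lambda^{-1/4}
$$
for each $\lambda\geq\lambda_0$. Let $N$ be the limit given by Theorem \ref{LimitThm}. By Fatou's lemma, $E_{rel}[N;\lambda]$ satisfies the same bound. Now let $\lambda\to\infty$.
\end{proof}

\section{$E_{rel}$-minimizers}
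In this section we prove Theorems \ref{MinThm} and \ref{MainThm}. We begin by minimizing in $\cS$.

\begin{prop}\label{MinProp}
If $X$ is irreducible, then $E_{rel}$ attains a finite minimum on $\cS$.
\end{prop}

\begin{proof}
We first find an element of $\cH$ with finite entropy. Extend $(g_*,f_*)$ from $\{r\geq r_*\}$ to any pair $(g,f_0)$ on $M$. In terms of $v=e^{f/2}$,
\begin{equation}\label{vEqn}
v\,p=4\Delta v-(R+3)v-2v\log v .
\end{equation}
Let $z>0$ be a smooth function that equals $f_0^{-7/4}e^{-f_0/2}$ for large $r$. Put $v=e^{f_0/2}+Az$ with $A>0$. For large $r$, the convexity of $v\log v$ and \eqref{ExpanderEqn} give
$$
v\,p\leq A\left(4\Delta z-(R+f_0+5)z\right)=Az\left(-1+O(r^{-2})\right).
$$
So $p\leq0$ outside a compact set that does not depend on $A$. On that set, $\Delta v/v$ stays bounded and $\log v\to\infty$ as $A\to\infty$. Hence $p\leq0$ on $M$ for large $A$. Since $f-f_*=O(r^{-7/2}e^{-r^2/4})$, the pair is thin and has finite entropy. Theorem \ref{ReplaceThm} now gives $\inf_\cS E_{rel}<\infty$.

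Let $N_i\in\cS$ be a minimizing sequence. The self-similar flows of the $N_i$ satisfy $|\Rm|\leq C/t$, so Shi's estimates bound all derivatives of the curvature. By \eqref{ExpanderEqn}, the potentials are locally bounded with all derivatives. Hence a subsequence converges to some $N$, and (S1)--(S3) pass to the limit. By Fatou's lemma and Theorem \ref{AlmostMonoThm},
$$
E_{rel}[N;\lambda]\leq\liminf_{i\to\infty}E_{rel}[N_i;\lambda]\leq\inf_\cS E_{rel}+C\lambda^{-1/4}.
$$
Letting $\lambda\to\infty$ shows that $N$ is a minimizer. Its entropy is not $-\infty$, by Theorem \ref{AlmostMonoThm}.
\end{proof}

To study the core we use a conformal change that is special to dimension three.

\begin{lem}\label{NegativeLem}
Let $(N,g,f)$ be an element of $\cS$ or a conical expander on $M$. Then $f\geq R\geq-\frac32$. For large $L$, the set $\{f<L\}$ carries a complete metric $\hat g$ of pinched negative curvature that equals $e^{2f}g$ on $\{f\leq L-1\}$. The injectivity radius of $\hat g$ tends to infinity as $f\to L$.
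\end{lem}

\begin{proof}
The maximum principle on the self-similar flow gives $R\geq-\frac32$, and \eqref{ExpanderEqn} gives $f\geq R$. In dimension three, every tangent plane $\Pi$ satisfies $\tr_\Pi\Ric=\sec(\Pi)+\frac R2$. Hence
$$
\sec(\Pi)-\tr_\Pi\nabla^2f=-\tfrac R2-1\leq-\tfrac14 .
$$
Take $L$ so large that $\{f\geq L-1\}$ lies in the conical end, and that $\nabla^2f>0$ and $\nabla f\neq0$ there. Choose a smooth convex function $w$ on $(-\infty,L)$ with $w(s)=s$ for $s\leq L-1$ and $w'(s)=(L-s)^{-1}$ near $L$. The metric $\hat g=e^{2w(f)}g$ is complete, and
$$
e^{2w}\,\widehat{\sec}(\Pi)=\sec(\Pi)-w'\tr_\Pi\nabla^2f-w''|\nabla^\Pi f|^2-w'^2|\nabla^\perp f|^2\leq-\tfrac14 .
$$
Near $\{f=L\}$ the metric is conformally compact, and its curvature approaches a negative multiple of $|\nabla f|^2$. Away from this surface, $w(f)$, $\nabla f$ and $\Rm$ are bounded. This proves the remaining claims.
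\end{proof}

\begin{prop}\label{CuspProp}
Suppose $X$ is irreducible and $\pi_1(X)$ contains no $\mathbb{Z}^2$. If $N\in\cS$ has finite entropy and noncompact core, then some element of $\cH$ has entropy less than $E_{rel}[N]$.
\end{prop}

\begin{proof}
\emph{Step 1: the ends of the core.} By (S2), the core has finite volume, and on it $g$ and $\hat g$ are uniformly equivalent with all derivatives. Apply the thick-thin decomposition for pinched negative curvature to $\hat g$; see \cite[Section 10]{BGS}. For a small Margulis constant, the thin part lies in $N^c$. By finiteness of volume, the thick part meets $N^c$ in a compact set. So $N^c$ is the union of a compact submanifold $K$ and finitely many cusps. Each cusp is the quotient of a horoball by a virtually nilpotent group that acts cocompactly on horospheres. As $N$ is orientable by (S3), the cross-sections are tori $\bT_1,\dots,\bT_m$.

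\emph{Step 2: $X$ is a Dehn filling of $K$.} Embed $K$ in $X$ using (S3). No $\bT_j$ is $\pi_1$-injective in $X$, so by the loop theorem each has a compressing disk $D_j$. The sphere obtained by compressing bounds a ball. Hence $\bT_j$ bounds a compact region $U_j$ disjoint from $\Sigma$. Moreover, either $U_j$ is a solid torus, or its union with a neighborhood of $D_j$ is a ball; see \cite[Section 1.2]{Hatcher}. Every component of $K$ meets $\Sigma$. It follows that the $U_j$ are disjoint, that they meet $K$ only along the tori, and that $X=K\cup\bigcup_jU_j$.

If $U_j$ is not a solid torus, replace it by a solid torus whose meridian meets $\partial D_j$ once. This replaces a ball by a ball, so it does not change $X$ relative to $\Sigma$. Do this for one $j$ at a time. We obtain a slope on each $\bT_j$ such that the Dehn filling of $K$ along these slopes is diffeomorphic to $X$ relative to $\Sigma$.

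\emph{Step 3: collars deep in a cusp.} Fix a cusp. Let $b_0$ be its $\hat g$-Busemann function, increasing into the cusp. It is $C^2$, with unit gradient and bounded Hessian, and its gradient flow contracts horospheres exponentially \cite{HI}. Mollify $b_0$ at a small fixed scale by means of the exponential map. This gives a smooth function $b$ that is $C^1$-close to $b_0$ and has bounded derivatives of all positive orders.

For large $a$, the torus $\bT^a=\{b=a\}$ meets each gradient line of $b_0$ once, at an angle bounded away from zero. Hence, as $a\to\infty$, both the diameter of $\bT^a$ and the length of the chosen slope on it tend to zero. The Gauss curvature $\kappa$ of the metric induced by $g$ is bounded with all derivatives.

Write the induced metric as $e^{2w}g_\bT$, where $g_\bT$ is flat and $w$ has a zero. Then $\Delta w=-\kappa$. Interior estimates in exponential charts give $\sup|\nabla w|\leq C(1+\sup|w|)$. Also $\sup|w|\leq\operatorname{diam}(\bT^a)\sup|\nabla w|$. So $w\to0$, and all its derivatives stay bounded.

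Use the flow of $\nabla b/|\nabla b|^2$ to identify $\{b\geq a\}$ with a product. Let $s=(b-a)/|\nabla b|(x_a)$ for some $x_a\in\bT^a$. On $\bT^a\times[0,1]$, the metric $g$ is uniformly equivalent to $g_\bT+ds^2$, and $g$ and $f$ are bounded in $C^2$, independently of $a$. At $s=0$, both $g-g_\bT-ds^2$ and $f-f(x_a)$ tend to zero as $a\to\infty$. Thus Lemma \ref{FillingLem} applies for large $a$.

\emph{Step 4: filling.} In each cusp, replace $\{b\geq a\}$ by the solid torus of Lemma \ref{FillingLem}. By Step 2 we obtain a pair on $M$. It satisfies $p\leq0$ and agrees with $N$ on the conical end, so it lies in $\cH$. Its core has strictly smaller weighted volume than $N^c$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{MinThm}]
Let $N$ be the minimizer of Proposition \ref{MinProp}. By Theorem \ref{ReplaceThm}, every element of $\cH$ has entropy at least $E_{rel}[N]$. So, by Proposition \ref{CuspProp}, $N^c$ is compact. Apply (S3) with $K=N^c$. The image of the embedding is open and closed, so the embedding is a diffeomorphism onto $X$. Hence $N$ is a conical expander on $M$. It belongs to $\cH$ and minimizes $E_{rel}$ there.
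\end{proof}

\begin{proof}[Proof of Theorem \ref{MainThm}]
Theorem \ref{MinThm} shows that (1) implies (2), and (2) trivially implies (3). Assume (3). By Lemma \ref{NegativeLem}, the interior of $X$ has a complete metric of pinched negative curvature whose injectivity radius is bounded below. Its universal cover is $\mathbb{R}^3$, so $X$ is irreducible. There are no parabolic deck transformations. So a non-trivial abelian subgroup of $\pi_1(X)$ preserves an axis and is cyclic.
\end{proof}

\appendix

\section{An auxiliary lemma}
The next estimate combines a Gaffney-type weight with Kotschwar's method of coupling a parabolic inequality to an ordinary differential inequality \cite{Kot1,Kot2}.

\begin{lem}\label{EnergyLem}
Let $g(t)$ be the metric of an exterior flow. On $\{r>\Lambda'\sqrt t\}$, for $t$ in some interval, let $Z=O_\infty(tr^{-2})$ be a symmetric two-tensor, $V=O_\infty(tr^{-3})$ a vector field and $z=O_\infty(t^2r^{-2})$ a function. Suppose
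\begin{equation}\label{SystemEqn}
\begin{split}
|\Box Z+\cL_Vg|+\sqrt t\,|\partial_tV|&\leq Cr^{-2}\left(|Z|+\sqrt t\,|\nabla Z|\right),\\
|\Box z|&\leq C\left(|Z|+r|V|\right).
\end{split}
\end{equation}
Let $\sigma=r^2/4t$ and $W=\alpha(\sigma-\sigma_0)e^{\min\{\sigma,L\}}$, where $\alpha$ is a fixed cutoff that is $0$ on $(-\infty,0]$ and $1$ on $[1,\infty)$. There are $\sigma_0$, $\epsilon>0$ and $C$, depending only on the constants in the hypotheses, so that for all $L>\sigma_0+1$ the energy
$$
I_L(t)=t^{-3/2}\int W^2\left(|Z|^2+r^2|V|^2+\epsilon t^{-2}z^2\right)dv
$$
satisfies
\begin{equation}\label{EnergyEqn}
tI_L'\leq-\tfrac12I_L+C .
\end{equation}
\end{lem}

\begin{proof}
By scaling it suffices to compute at $t=1$. Since $W$ is bounded, the decay hypotheses justify differentiating under the integral and integrating by parts. The strip $\{\sigma_0\leq\sigma\leq\sigma_0+1\}$ contributes at most a constant independent of $L$. All integrals below are taken over $\{\sigma>\sigma_0+1\}$.

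Let $\iota$ be the indicator function of $\{\sigma<L\}$. By \eqref{RadialEqn},
$$
\partial_tW=-\iota\sigma W,\qquad|\nabla W|\leq C\iota\sqrt\sigma\,W,\qquad W\partial_tW+|\nabla W|^2\leq C\sigma^{-1}W^2 .
$$
Put $a=W|Z|$, $b=|\nabla(WZ)|$ and $c=W|V|$. Then
$$
W|\nabla Z|+W^{-1}|\nabla(W^2Z)|\leq C\left(b+\iota\sqrt\sigma\,a\right).
$$
Write $I_L=I^Z+I^V+\epsilon I^z$. Integration by parts turns $W^2\langle Z,\Delta Z\rangle$ into $|\nabla W|^2|Z|^2-b^2$. It turns $W^2\langle Z,\cL_Vg\rangle$ into $-2\langle\Div(W^2Z),V\rangle$. With $|\Rm|\leq C\sigma^{-1}$, we obtain
\begin{align*}
(I^Z+I^V)'\leq{}&-\int\left(\tfrac32a^2+2b^2+\left(\tfrac32+2\iota\sigma\right)r^2c^2\right)dv\\
&+C\int\left(\sigma^{-1/2}(a^2+b^2+r^2c^2)+c\left(a+b+\iota\sqrt\sigma\,a\right)\right)dv+C(\sigma_0).
\end{align*}
By Young's inequality,
$$
Cc\left(a+b+\iota\sqrt\sigma\,a\right)\leq\tfrac14(a^2+b^2)+C'(1+\iota\sigma)c^2 .
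$$
Since $r^2=4\sigma$, all error terms are absorbed when $\sigma_0$ is large. Thus
$$
(I^Z+I^V)'\leq-(I^Z+I^V)+C .
$$
In the same way,
\begin{align*}
(I^z)'&\leq-3I^z+C\int W^2|z|\left(|Z|+r|V|\right)dv+C\\
&\leq-I^z+C(I^Z+I^V)+C .
\end{align*}
Choosing $\epsilon$ small gives \eqref{EnergyEqn}.
\end{proof}

\section{Geometric computations}

\begin{lem}\label{FillingLem}
For each $A$ there is an $\epsilon>0$ with the following property. Let $(\bT,g_\bT)$ be a flat torus with a simple closed geodesic $\mathfrak m$ of length at most $\epsilon$, and let $\bar g=g_\bT+ds^2$. Let $(g,f)$ be a pair on $\bT\times[0,1]$ with $p=0$, and let $f_0\geq-\frac32$ be a constant. Suppose
$$
g\geq A^{-1}\bar g,\qquad\|g\|_{C^2(\bar g)}+\|f\|_{C^2(\bar g)}\leq A,\qquad|g-\bar g|+|f-f_0|\leq\epsilon\ \text{ at }s=0 .
$$
Then the solid torus with boundary $\bT\times\{0\}$ and meridian $\mathfrak m$ carries a pair with $p\leq0$ that agrees with $(g,f)$ near the boundary. Its weighted volume is less than that of $\bT\times[0,1]$.
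\end{lem}

\begin{proof}
Constants $C$ depend only on $A$. We choose $\delta>0$ small in terms of $A$, and then $\epsilon\leq\delta$ small in terms of $\delta$.

Interpolate on $\{\delta\leq s\leq2\delta\}$ to get a pair $(g_1,f_1)$ that equals $(g,f)$ for $s\leq\delta$ and $(\bar g,f_0)$ for $s\geq2\delta$. On this region $|g-\bar g|+|f-f_0|\leq C\delta$. So $(g_1,f_1)$ has first derivatives bounded by $C$ and second derivatives bounded by $C/\delta$. Hence $p_1=p(g_1,f_1)$ vanishes for $s\leq\delta$, is at most $C/\delta$ for $\delta\leq s\leq2\delta$, and is at most $-\frac32$ for $s\geq2\delta$.

Fix a smooth concave function $\psi\colon[0,4]\to[\frac9{10},1]$ that equals $1$ near $0$. We require $-\psi''$ to be non-decreasing on $[0,2]$, positive on $[1,2]$ and zero on $[3,4]$. Then $|\psi'|+|\log\psi|\leq C|\psi''|$ on $[0,2]$. Let $\Psi=\psi(s/\delta)$ and $f_2=f_1+2\log\Psi$. We have
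$$
p(g_1,f_2)=p_1+4\Psi^{-1}\left(\Delta\Psi+\langle\nabla f_1,\nabla\Psi\rangle\right)-2\log\Psi .
$$
For $s\leq2\delta$ this is at most
$$
p_1-|\psi''|\left(C^{-1}\delta^{-2}-C\delta^{-1}-C\right),
$$
which is non-positive for small $\delta$. For $2\delta\leq s\leq4\delta$ it is at most $-\frac32-2\log\frac9{10}<0$. Near $s=4\delta$ the metric is $\bar g$, and
$$
e^{f_2/2}=v_1-q(s-4\delta),\qquad\text{where }0<q\leq C/\delta\ \text{ and }\ 2\log v_1\geq-2 .
$$

It remains to close up at $s=4\delta$. Let $2\pi\varrho$ be the length of $\mathfrak m$. Fix a rotationally symmetric disk of non-negative curvature that is a cylinder of radius one near its boundary. Let $D$ be this disk scaled by $\varrho$, and let $\kappa\geq0$ be its Gauss curvature. The torus $\bT$ is the quotient of $\partial D\times\mathbb{R}$ by a screw motion. Attach the corresponding quotient of $D\times\mathbb{R}$, which is a solid torus with meridian $\mathfrak m$.

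On $D$ solve $\Delta v=q\varrho\kappa$ with $v=v_1$ on $\partial D$. The solution is radial and is linear on the cylindrical collar. By the Gauss--Bonnet theorem, its outward normal derivative is $q$. So $v$ extends $e^{f_2/2}$ smoothly. By scaling, $|v-v_1|\leq Cq\varrho$. For small $\epsilon$, the function $v$ is therefore positive, and \eqref{vEqn} gives
$$
p=\left(4q\varrho/v-2\right)\kappa-2\log v-3\leq0 .
$$

The new solid torus has weighted volume at most $C(\delta+\varrho)\operatorname{Area}(\bT)$. The weighted volume of $\bT\times[0,1]$ is at least $C^{-1}\operatorname{Area}(\bT)$. The former is smaller when $\delta$ is small.
\end{proof}

\end{document}
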